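\documentclass[11pt,reqno]{amsart}
\usepackage{amsthm,amssymb,amsmath}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\newcommand{\loc}{{\rm loc}}
\newcommand{\Rey}{\mathsf{R}}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Stationary flows beyond the largest critical space]{On stationary
Navier--Stokes flows beyond the largest critical space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a finite energy weak solution of the stationary Navier--Stokes
system in dimension five or six is smooth if its local Reynolds number stays
bounded along one sequence of scales. In every dimension, it is smooth if the
Reynolds number at scale $r$ is $O(\log^{2/3}\frac1r)$; this is weaker than
belonging to $B^{-1}_{\infty,\infty}$. Neither smallness nor an energy
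inequality is assumed. We also show that there are no non-zero entire solutions
in $\dot B^{-1}_{\infty,\infty}$.
\end{abstract}

\maketitle

\section{Introduction}

\textbf{1.~}How large does a solution of the stationary Navier--Stokes system
\begin{equation}
\label{ns}
-\Delta u+u\cdot\nabla u+\nabla p=0,\qquad \dv u=0
\qquad\text{in }\Omega\subset\mathbb R^d,\quad d\geq5,
\end{equation}
have to be in order to have a singularity? By a \emph{weak solution} we mean a
field $u\in W^{1,2}_{\loc}(\Omega)$ that satisfies \eqref{ns} in the sense of
distributions, for some $p$. Weak solutions are smooth if $d\leq4$ \cite{Ge}.
If $d\geq5$, the Dirichlet integral is supercritical for the scaling
$u\mapsto\lambda u(\lambda\,\cdot)$, and the case $d=5$ is a standard model for
the three-dimensional evolution problem \cite{St1}. The first singularities
that one would like to exclude are those of Type I, for which some
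scale-invariant norm of $u$ is finite but not small.

We measure the size of $u$ by its mean values. Fix a radial function
$0\leq\kappa\in C_c^\infty(B_1)$ with $\int\kappa=1$, and put
$\kappa_r:=r^{-d}\kappa(\cdot/r)$. Here $B_r(x)$ is the open ball, and
$B_r:=B_r(0)$.

\begin{definition}
The \emph{Reynolds number} of $u$ at point $x$ and scale $r$, and its maximal
function, are
$$
\Rey(x,r):=r\,|(\kappa_r*u)(x)|,\qquad \Rey^*(x,R):=\sup_{0<r<R}\Rey(x,r).
$$
\end{definition}

The absolute value is taken after averaging, so cancellations in $u$ are
allowed to help. The function $\Rey$ is bounded for each of the following
classes of fields:

1) $L^d$ and weak $L^d$;

2) fields with $|u(x)|\leq C/{\rm dist}(x,\Sigma)$, where $\Sigma$ is an affine
subspace of codimension at least two;

3) the Morrey class $\int_{B_r(x)}|u|\leq Cr^{d-1}$;

4) ${\rm BMO}^{-1}$;

5) the Besov space $\dot B^{-1}_{\infty,\infty}$, which contains 1)--4) and is
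the largest critical space.

\smallskip

We exclude Type I singularities for all these classes, in all dimensions, and
prove the corresponding Liouville theorem. In fact, a singularity forces $\Rey$
to exceed every multiple of $\log^{2/3}\frac1r$. If $d=5,6$, it also forces
$\Rey$ to be large at \emph{every} small scale.

\medskip

\textbf{2.~}The existence of at least one regular solution for large forces is
due to Frehse--R\r{u}\v{z}i\v{c}ka \cite{FR1,FR2}, Struwe \cite{St2}, Li--Yang
\cite{LY} and, on $\mathbb R^d$ and on the torus for all $d$, to Wang--Yang
\cite{WY}. Much less is known about a given weak solution. Under the local
energy inequality (``suitable'' solutions) one has partial regularity for
$d=5,6$, see \cite{St1,DS}; see also \cite{LYu} for a recent single-scale
criterion.

Large scale-invariant bounds were treated recently. Answering a question of
\v{S}ver\'ak \cite{Sv}, Bang--Gui--Liu--Wang--Xie \cite{BGLWX} proved that a
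solution in $\mathbb R^d\setminus\{0\}$, $d\geq4$, with $|u|\leq C/|x|$ is zero.
Gui--Liu--Wang--Xie \cite{GLWX} proved regularity and a Liouville theorem in
class 2), with $\Sigma$ a line and $d\geq5$. Chen--Wang--Wang--Yang--Yu
\cite{CWWYY} obtained rigidity and removability of isolated singularities for
$d=5$ under Morrey bounds on $|u|^3$ or $|\nabla u|^2$. (Their bounds are
centred at one point, and our theorems do not contain these results.) In
dimension three, Liouville theorems involving ${\rm BMO}^{-1}$ are due to
Seregin \cite{Se} and Chae--Wolf \cite{CW}.

The closest earlier result is the criterion of Frehse--R\r{u}\v{z}i\v{c}ka
\cite{FR3}, which gives interior regularity if $u\in L^s$ with $s\geq4$ and
$s>d/2$. Since $W^{1,2}\cap B^{-1}_{\infty,\infty}\subset L^4$, it covers
bounded $\Rey$ when $d\leq7$. The hypotheses of Theorem \ref{thm1} below do not
provide $u\in L^4$.

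\medskip

\textbf{3.~}Let us explain the role of $L^4$. The head pressure
$\theta:=p+\frac12|u|^2$ of a smooth solution satisfies
\begin{equation}
\label{head}
-\Delta\theta+u\cdot\nabla\theta=-|\omega|^2,\qquad
|\omega|^2:=\tfrac12\sum_{i,j}(\partial_iu_j-\partial_ju_i)^2 .
\end{equation}
Following \cite{FR1,FR2,FR3}, one bounds $\theta$ from above by testing
\eqref{head} with a solution of the adjoint equation, and then deduces
regularity from this bound.

\smallskip

(a) If $u\in L^4$, then $\theta\in L^2$, equation \eqref{head} holds in
distributions, and the testing can be justified.

\smallskip

(b) Otherwise, \eqref{head} is not available. We mollify \eqref{ns} at scale
$r$, as in Constantin--E--Titi \cite{CET}, and solve the adjoint equation with
the mollified drift. The Reynolds stress, of size $r^2|\nabla u|^2$, is then
paired with a matrix $\Phi$ built from the adjoint solution. Bernstein's method
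gives
$$
r^2|\Phi|\leq C\big(1+\sup_x\Rey(x,r)\big)^{3/2}.
$$
Only the single scale $r$ appears here. Since $r^2\Phi$ is small outside a set
of small measure, the error disappears along a suitable sequence of scales.

\smallskip

(c) To localize, we need a bound on the adjoint solution away from its source
that depends only on a negative norm of the drift. The corresponding energy
inequality has a sublinear power of the gradient, over a larger ball, on its
right-hand side. We remove it by the iteration of Kinzebulatov--Vafadar
\cite{KV}.

\section{Main results}

Fix $q<\infty$ with $q\geq6$ and $q>d-1$. If $u$ is defined in $B_{2R}(x_0)$ and
$B=B_R(x_0)$, set
$$
K_q(B):=\Big(\frac1{|B|}\int_B\Rey^*(x,R)^q\,dx\Big)^{1/q},\qquad
K_\infty(B):=\sup_{x\in B}\Rey^*(x,R).
$$
Both quantities are scale-invariant. The letters $C$, $N$ denote \emph{generic}
constants, i.e.\ constants determined by $d$, $q$, $\kappa$. They may change from
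line to line.

\begin{theorem}
\label{thm1}
Let $u$ be a weak solution of \eqref{ns}, and let $B\subset\subset\Omega$ be a
ball. Assume one of the following:

{\rm(\textit{i})} $\displaystyle\liminf_{r\downarrow0}\,\sup_{x\in B}\Rey(x,r)<\infty$
and, if $d\geq7$, also $\Rey^*(\cdot,r_0)\in L^q(B)$ for some $r_0>0$;

{\rm(\textit{ii})} $\displaystyle\sup_{x\in B}\Rey(x,r)=O\big(\log^{2/3}\tfrac1r\big)$
as $r\downarrow0$.

\noindent Then $u\in C^\infty(B)$.
\end{theorem}

Thus, if $d=5,6$ and a weak solution has a singular point in $B$, then
$\sup_B\Rey(\cdot,r)\to\infty$ as $r\downarrow0$.

\begin{remark}
If $d=5,6$, condition (\textit{i}) implies no integrability beyond the Sobolev
exponent. Indeed, the fields with
$\liminf_{r\downarrow0}\sup_B\Rey(\cdot,r)=0$ form a $G_\delta$ subset of
$W^{1,2}$ that contains all smooth fields, and so is residual. On the other
hand, $W^{1,2}\cap L^s(B)$ is meagre for $s>\frac{2d}{d-2}$.
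\end{remark}

The proof gives an a priori estimate that involves no norm of $\nabla u$ or $p$.

\begin{theorem}
\label{thm2}
There are generic constants $C$, $N_0$ such that every smooth solution of
\eqref{ns} in $B_{2R}(x_0)$ satisfies
$$
|u(x_0)|\leq R^{-1}\exp\Big(C\big(1+K_q(B_R(x_0))\big)^{N_0}\Big).
$$
\end{theorem}

\begin{theorem}
\label{thm3}
A weak solution of \eqref{ns} in $\mathbb R^d$ with
$\sup_{x,r}\Rey(x,r)<\infty$, in particular one that belongs to
$\dot B^{-1}_{\infty,\infty}$, is identically zero. The same is true of a smooth
solution with
$$
\liminf_{R\to\infty}\,(\log R)^{-1/N_0}K_q(B_R)=0.
$$
\end{theorem}

\section{Mollified solutions}

We write
$$
u^r:=\kappa_r*u,\qquad \gamma_r:=\kappa_r*\kappa_r,\qquad
\Rey^*(x):=\Rey^*(x,1).
$$
Further, $(f)_B$ is the mean of $f$ over $B$, $\mathcal M$ is the
Hardy--Littlewood maximal operator, and $(\dv F)_j:=\sum_i\partial_iF_{ij}$.

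\smallskip

1) Let $B_\delta(x)\subset B_t$, $\delta\leq1$, and put
$H:=\mathcal M(\mathbf 1_{B_t}|\nabla u|)$. For a.e.\ such $x$ and all
$r<\delta$, the Poincar\'e inequality gives $|u(x)-u^r(x)|\leq CrH(x)$. Hence
$|u(x)|\leq CrH(x)+\Rey^*(x)/r$. Minimizing in $r$, as in Hedberg \cite{H}, we get
\begin{equation}
\label{hed}
|u(x)|^2\leq C\,\Rey^*(x)H(x)+C\delta^{-2}\Rey^*(x)^2.
\end{equation}

2) Since $\nabla p=\dv(\nabla u-u\otimes u)$, Ne\v{c}as' inequality gives, on any
ball $B$,
\begin{equation}
\label{press}
\|p-(p)_B\|_{L^s(B)}\leq C\big(\|\nabla u\|_{L^s(B)}+\|u\|_{L^{2s}(B)}^2\big),
\qquad s=\tfrac32,\ 2.
\end{equation}
Also, $-\Delta p=\dv(u\cdot\nabla u)$ with
$u\cdot\nabla u\in L_{\loc}^{d/(d-1)}$. By interior elliptic estimates,
\begin{equation}
\label{press2}
\|\nabla p\|_{L^1(B_{3/4})}\leq C\big(\|u\|^2_{W^{1,2}(B_1)}+\|p\|_{L^1(B_1)}\big).
\end{equation}

3) Put
$$
w:=\gamma_r*u,\qquad \tau:=\gamma_r*(u\otimes u)-w\otimes w,\qquad
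\theta_r:=\gamma_r*p+\tfrac12|w|^2 .
$$
Then $-\Delta w+w\cdot\nabla w+\nabla(\gamma_r*p)=f$ with $f:=-\dv\tau$. Taking
the scalar product with $w$ and subtracting the divergence of this equation,
we obtain
$$
-\Delta\theta_r+w\cdot\nabla\theta_r=-|\omega_r|^2+f\cdot w-\dv f,
$$
where $\omega_r$ is the vorticity of $w$. Therefore, for every test function
$\psi$,
\begin{equation}
\label{moll}
\int\theta_r(-\Delta\psi-w\cdot\nabla\psi)+\int|\omega_r|^2\psi=\int\tau:\Phi,
\qquad \Phi:=\nabla(w\psi+\nabla\psi).
\end{equation}
If $u\in L^4_{\loc}$, then $\tau\to0$ in $L^2_{\loc}$ as $r\downarrow0$, while
$\Phi$ is bounded in $L^2$. In that case
\begin{equation}
\label{head2}
\int|\omega|^2\psi=\int\theta(\Delta\psi+u\cdot\nabla\psi).
\end{equation}

4) We need a stream matrix. Fix $m:=\frac12(d-1+q)$, so that $d-1<m<q$.

\begin{lemma}
\label{stream}
Let $u\in L^2(B_2)$, $\dv u=0$. Then $u=\dv F$ in $B_{3/4}$ for a skew-symmetric
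matrix $F$ with
$$
\|F\|_{L^m(B_{3/4})}\leq CA,\qquad A:=K_q(B_1)+\|u\|_{L^2(B_2)},
$$
provided that $A<\infty$.
\end{lemma}

\begin{proof}
Write $\kappa_{1/2}-\kappa=\dv\Psi$ with $\Psi\in C_c^\infty(B_1)$. For
$r\leq\frac1{16}$ we have in $B_{15/16}$
$$
(\gamma_{r/2}-\gamma_r)*u=(\kappa_{r/2}-\kappa_r)*(u^{r/2}+u^r)=\dv G_r,
$$
where $(G_r)_{ij}:=r^{1-d}\Psi_i(\cdot/r)*(u_j^{r/2}+u_j^r)$. On this ball
$\|G_r\|_q\leq CA$ and $\|G_r\|_2\leq CAr$. By interpolation, the norms
$\|G_r\|_m$ are summable over dyadic $r$. Thus $u=\gamma_{1/16}*u+\dv G$ with
$\|G\|_m\leq CA$.

Take $\chi\in C_c^\infty(B_{15/16})$ equal to $1$ on $B_{7/8}$, and let $U$ be the
Newtonian potential with $\Delta U=\chi u$. By the Calder\'on--Zygmund
inequality, $\|\nabla U\|_{L^m(B_1)}\leq CA$. The function $\dv U$ is harmonic in
$B_{7/8}$. So $h:=\nabla\dv U$ is divergence-free there, and $|h|\leq CA$ in
$B_{3/4}$. Now set
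$$
F_{ij}(x):=\partial_iU_j-\partial_jU_i
+\int_0^1t^{d-2}\big(x_ih_j(tx)-x_jh_i(tx)\big)\,dt .
$$
The first two terms have divergence $u-h$, and the integral has divergence $h$.
\end{proof}

\section{Caccioppoli's inequalities}

The next lemma is the iteration from \cite[proof of Proposition 1]{KV}, with a
general exponent. It is a relative of the classical absorption lemma
\cite[Lemma 6.1]{Gi}.

\begin{lemma}
\label{iter}
Let $0<t_0-s_0\leq1$, $0<\alpha<1$, $k>0$, $A\geq1$. Let $a\geq0$ be a bounded
function on $[s_0,t_0]$ such that
$$
a(s)\leq A(t-s)^{-k}\big(1+a(t)\big)^\alpha\qquad\text{for all }s<t.
$$
Then $a(s_0)\leq c(\alpha,k)\big(A(t_0-s_0)^{-k}\big)^{1/(1-\alpha)}$.
\end{lemma}

\begin{proof}
Put $s_j:=t_0-2^{-j}(t_0-s_0)$, $D_j:=(A(s_{j+1}-s_j)^{-k})^{1/(1-\alpha)}\geq1$
and $y_j:=a(s_j)/D_j$. Then $y_j\leq(1+2^{k/(1-\alpha)}y_{j+1})^\alpha$. The
number $y:=\sup_jy_j$ is finite and satisfies
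$y\leq(1+2^{k/(1-\alpha)}y)^\alpha$. Hence $y\leq c(\alpha,k)$.
\end{proof}

\begin{proposition}
\label{cacc}
Let $u$ be a weak solution in $B_2$.

{\rm(a)} If $u\in L^4_{\loc}(B_1)$ and $K_6(B_1)\leq K$, then
$\|u\|_{W^{1,2}(B_{1/2})}\leq C(K+K^3)$.

{\rm(b)} If $K_\infty(B_1)\leq K$, then
$\|u\|_{W^{1,2}(B_{1/2})}+\|u\|_{L^4(B_{1/2})}\leq C(K+K^3)$.
\end{proposition}

\begin{proof}
(a) We may assume $K>0$. Put $a(t):=\|\nabla u\|_{L^2(B_t)}$. Let
$\frac34\leq s<t\leq1$, $\delta:=t-s$, $s':=\frac12(s+t)$. By \eqref{hed},
H\"older's inequality and the maximal theorem,
$$
y:=\|u\|_{L^3(B_{s'})}\leq C\big(K^{1/2}a(t)^{1/2}+K\delta^{-1}\big).
$$
Let $0\leq\eta\in C_c^\infty(B_{s'})$ be equal to $1$ on $B_s$, with
$|\nabla\eta|\leq C/\delta$. Since $u\otimes u$ and $p$ are in $L^2(B_{s'})$, we
can test \eqref{ns} with $u\eta$. Using \eqref{press}, we find
$$
a(s)^2\leq\frac C\delta\int_{B_{s'}}\big(|\nabla u|+|u|^2+|p-(p)_{B_{s'}}|\big)|u|
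\leq\frac C\delta\big(a(t)y+y^3\big).
$$
Let $\Lambda:=K+K^3$. Then $K^{1/2}+K^{3/2}\leq2\Lambda^{1/2}$ and
$K^3\leq\Lambda^2$, so
$$
a(s)/\Lambda\leq C\delta^{-2}\big(1+a(t)/\Lambda\big)^{3/4}.
$$
Lemma \ref{iter} gives $a(3/4)\leq C\Lambda$. By \eqref{hed},
$\|u\|_{L^3(B_{1/2})}\leq C\Lambda$.

(b) By \eqref{hed}, $u\in L^4_{\loc}(B_1)$. So the proof of (a) applies and
$a(3/4)\leq C\Lambda$. Another application of \eqref{hed} bounds the $L^4$ norm.
\end{proof}

\begin{proposition}
\label{supb}
Let $F$ be a smooth skew-symmetric matrix on $\bar B_1$, and $b=\dv F$. If
$0<\phi\in C^\infty(\bar B_1)$ and $-\Delta\phi-b\cdot\nabla\phi=0$, then
$$
\sup_{B_{1/2}}\phi\leq CA^N\|\phi\|_{L^1(B_1)},\qquad A:=1+\|F\|_{L^m(B_1)}.
$$
\end{proposition}

\begin{proof}
\textit{Step 1.} Let $v:=\phi^k$, $k\geq1$. This is a subsolution. For a
Lipschitz cut-off function $\eta$, skew-symmetry gives
$$
\int(b\cdot\nabla v)v\eta^2=-2\sum_{i,j}\int F_{ij}\,\partial_jv\;v\eta\,\partial_i\eta .
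$$
Therefore
\begin{equation}
\label{en}
\int|\nabla v|^2\eta^2\leq C\int(1+|F|)^2v^2|\nabla\eta|^2 .
\end{equation}
We let $\eta$ vary only across good spheres, a device used in \cite{FR2,BS}. Let
$\frac12\leq s<t\leq1$ and $\delta:=t-s$. Let $S$ be the set of
$\varrho\in(s,t)$ for which the integral over $\partial B_\varrho$ of each of
$(1+|F|)^m$, $v^2$, $|\nabla v|^2$ is at most $4/\delta$ times its integral over
$B_t$. Then $|S|\geq\delta/4$. Take $\eta(x):=|S\cap(|x|,t)|/|S|$. The
Gagliardo--Nirenberg inequality on $\partial B_\varrho$ reads
$$
\|v\|_{L^{2m/(m-2)}(\partial B_\varrho)}\leq
C\|v\|^\alpha_{W^{1,2}(\partial B_\varrho)}\|v\|^{1-\alpha}_{L^2(\partial B_\varrho)},
\qquad\alpha:=\frac{d-1}m<1 .
$$
Applying it in \eqref{en}, after H\"older's inequality on each sphere, we get
$$
\|v\|_{W^{1,2}(B_s)}\leq
CA\delta^{-2}\|v\|^\alpha_{W^{1,2}(B_t)}\|v\|^{1-\alpha}_{L^2(B_t)} .
$$

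\textit{Step 2.} We apply Lemma \ref{iter} on $[s,t]$ to
$a(\varrho):=\|v\|_{W^{1,2}(B_\varrho)}/\|v\|_{L^2(B_t)}$. This gives
$$
\|v\|_{W^{1,2}(B_s)}\leq C(A/\delta)^N\|v\|_{L^2(B_t)}
$$
with constants independent of $k$. The Sobolev inequality and Moser's
iteration over $k=(\frac d{d-2})^j$ now yield
$$
\sup_{B_s}\phi\leq C(A/\delta)^N\|\phi\|_{L^2(B_t)}
\leq C(A/\delta)^N\big(\sup_{B_t}\phi\big)^{1/2}\|\phi\|_{L^1(B_1)}^{1/2}.
$$
It remains to apply Lemma \ref{iter} to
$a(s):=\sup_{B_s}\phi/\|\phi\|_{L^1(B_1)}$.
\end{proof}

\section{Proof of Theorem \ref{thm1}}

It is enough to show that $u$ is bounded near each point of $B$, because
bounded weak solutions are smooth by the interior estimates for the Stokes
system. After a translation and a rescaling, the point is the origin,
$u\in W^{1,2}(B_2)$, and (\textit{i}) or (\textit{ii}) holds in $B_1$.

We may also assume that $K_q(B_1)<\infty$. In case (\textit{i}) with $d\geq7$
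this is a hypothesis. If $d=5,6$, we take $q=6$: then $u\in L^3(B_2)$, and
$\Rey^*$ is dominated by the Riesz potential of order one of
$\mathbf 1_{B_2}|u|$, which is in $L^6(B_1)$. In case (\textit{ii}), put
$f:=2+\mathcal M(\mathbf 1_{B_2}|u|)\in L^2(B_1)$. We have $\Rey(x,r)\leq Crf(x)$.
Using this for $r\leq1/f(x)$, and (\textit{ii}) for larger $r$, we see that
$\Rey^*$ is bounded by a multiple of $\log^{2/3}f\in L^q(B_1)$.

We normalize the pressure by $(p)_{B_1}=0$ and set
$$
E:=1+K_q(B_1)+\|u\|_{W^{1,2}(B_2)}.
$$
By \eqref{hed}, \eqref{press} and \eqref{press2},
\begin{equation}
\label{basic}
\|u\|^2_{L^3(B_1)}+\|p\|_{L^{3/2}(B_1)}+\|\nabla p\|_{L^1(B_{3/4})}\leq CE^2 .
\end{equation}

\subsection{The adjoint problem}

Let $0<r<\frac1{100}$, $D:=B_{2/3}$, and let $\rho$ be any number such that
$$
\rho\geq1+\sup_{B_1}\Rey(\cdot,r).
$$
Since $w=\kappa_r*u^r$,
\begin{equation}
\label{wb}
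|\nabla^kw|\leq C\rho\,r^{-1-k}\quad\text{in }D,\qquad k=0,1,2.
\end{equation}
Fix $0\leq g\in C_c^\infty(B_{1/4})$, $g\not\equiv0$. Let
$\phi\in C^\infty(\bar D)$ solve
$$
\mathcal L\phi:=-\Delta\phi-w\cdot\nabla\phi=g\quad\text{in }D,\qquad
\phi=0\quad\text{on }\partial D.
$$
Then $\phi>0$ in $D$. We denote by $c$ constants that may depend on $u$ and $g$,
but not on $r$ or $\rho$.

\begin{proposition}
\label{adj}
We have $\|\phi\|_{L^\infty(D)}\leq C\|g\|_\infty$ and
$\|\phi\|_{L^1(D)}\leq C\|g\|_1$. Moreover,
\begin{gather}
|\nabla\phi|^2+|\nabla^2\phi|\leq c\rho r^{-2}\quad\text{in }B_{1/2},\label{bern}\\
\|\nabla\phi\|_{L^4(B_{1/2})}+\|\nabla^2\phi\|_{L^2(B_{1/2})}\leq c.\label{h2}
\end{gather}
\end{proposition}

\begin{proof}
\textit{Step 1.} Since $\dv w=0$, the drift disappears when the equation is
tested with $(\phi-k)_+$, $k\geq0$. So Stampacchia's truncation argument gives
the $L^\infty$ bound, with a constant independent of $w$. The same bound holds for
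the solution $\phi^*$ of $-\Delta\phi^*+w\cdot\nabla\phi^*=1$ with zero boundary
values. Hence $\int\phi=\int g\phi^*\leq C\|g\|_1$.

\smallskip

\textit{Step 2 (Bernstein's method).} Put $\mu:=\rho r^{-2}\geq1$. By \eqref{wb},
$|w|+|\nabla w|\leq C\mu$ and $|\nabla^2w|\leq C\mu^{3/2}$. Differentiating the
equation, we obtain
\begin{align}
\mathcal L\phi^2&=-2|\nabla\phi|^2+2g\phi,\notag\\
\mathcal L|\nabla\phi|^2&=-2|\nabla^2\phi|^2
+2\sum_{i,j}\partial_iw_j\,\partial_i\phi\,\partial_j\phi
+2\nabla g\cdot\nabla\phi,\label{boch}\\
\mathcal L|\nabla^2\phi|^2&\leq-2|\nabla^3\phi|^2
+c\big(\mu|\nabla^2\phi|+\mu^{3/2}|\nabla\phi|+1\big)|\nabla^2\phi|.\notag
\end{align}
Let $\zeta\in C_c^\infty(D)$, $0\leq\zeta\leq1$, $\zeta=1$ on $B_{1/2}$. Absorbing
the cross terms that contain $\nabla\zeta$ into the negative terms, we get
\begin{align*}
\mathcal L(\zeta^2|\nabla\phi|^2)&\leq-\zeta^2|\nabla^2\phi|^2+c\mu|\nabla\phi|^2+c,\\
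\mathcal L(\zeta^4|\nabla^2\phi|^2)&\leq c\mu\zeta^2|\nabla^2\phi|^2+c\mu^2|\nabla\phi|^2+c.
\end{align*}
Choose first $c_1$ and then $c_2$ large, independently of $\mu$. The function
$$
Z:=\zeta^4|\nabla^2\phi|^2+c_1\mu\zeta^2|\nabla\phi|^2+c_2\mu^2\phi^2
$$
then satisfies
$\mathcal LZ\leq-\mu\zeta^2|\nabla^2\phi|^2-\mu^2|\nabla\phi|^2+c\mu^2$. It vanishes
on $\partial D$, so its maximum is attained at an interior point, where
$\mathcal LZ\geq0$. At that point $\zeta^2|\nabla^2\phi|^2\leq c\mu$ and
$|\nabla\phi|\leq c$. Thus $Z\leq c\mu^2$ in $D$, which proves \eqref{bern}.

\smallskip

\textit{Step 3.} Put $X:=\|\zeta^2\nabla^2\phi\|_2$ and
$Y:=\|\zeta\nabla\phi\|_4$. We integrate \eqref{boch} against $\zeta^4$ and move
$\mathcal L$ onto $\zeta^4$. Since $\|w\|_{W^{1,2}(D)}\leq c$, this gives
$$
X^2\leq c\int(1+|w|+|\nabla w|)\zeta^2|\nabla\phi|^2+c\leq c(Y^2+1).
$$
On the other hand,
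$$
Y^4=-\int\phi\dv\big(\zeta^4|\nabla\phi|^2\nabla\phi\big)\leq c(Y^2X+Y^3),
$$
so $Y^2\leq c(X+1)$. These two inequalities imply \eqref{h2}.
\end{proof}

\subsection{The upper bound on the head pressure}

\begin{proposition}
\label{headb}
$\theta\leq CE^N$ a.e.\ in $B_{1/4}$.
\end{proposition}

\begin{proof}
\textit{Step 1 (duality).} Let $0\leq\eta\in C_c^\infty(B_{1/2})$ be equal to $1$
on $B_{3/8}$. We take $\psi=\eta\phi$ in \eqref{moll}, discard the vorticity
term, and integrate by parts in the term with $\nabla\eta\cdot\nabla\phi$:
$$
\int\theta_rg\leq\int\phi\big(\theta_r\,w\cdot\nabla\eta
-2\nabla\theta_r\cdot\nabla\eta-\theta_r\Delta\eta\big)+\int|\tau||\Phi|.
$$
In $D$ we have $w=\dv(\gamma_r*F)$, with $F$ from Lemma \ref{stream}. The
function $g$ vanishes on balls of radius $\frac1{16}$ centred on the support of
$\nabla\eta$. So Propositions \ref{supb} and \ref{adj} give
$\phi\leq CE^N\|g\|_1$ on this support. By \eqref{basic}, the expression in
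brackets has $L^1$ norm at most $CE^3$. Hence
\begin{equation}
\label{dual}
\int\theta_rg\leq CE^N\int g+J(r),\qquad J(r):=\int|\tau||\Phi| .
\end{equation}
Since $\theta_r\to\theta$ in $L^1(B_{1/2})$ and $g$ is arbitrary, it remains to
prove that $\liminf_{r\downarrow0}J(r)=0$.

\smallskip

\textit{Step 2 (an estimate of the error).} The matrix $\Phi$ is supported in
$B_{1/2}$, and
$$
|\Phi|\leq c\big(|\nabla w|+(1+|w|)(1+|\nabla\phi|)+|\nabla^2\phi|\big).
$$
So, by \eqref{wb}--\eqref{h2},
\begin{equation}
\label{Phi}
\|\Phi\|_\infty\leq c\rho^{3/2}r^{-2},\qquad
\|\Phi\|_2\leq c\big(1+\|w\|_{L^4(B_{1/2})}\big).
\end{equation}
Next,
$\tau(x)=\int\gamma_r(x-y)\,(u(y)-w(x))\otimes(u(y)-w(x))\,dy$. Therefore
$$
|\tau|\leq2\gamma_r*|u-w|^2+8r^2G^2,\qquad G(x):=\sup_{B_{2r}(x)}|\nabla w|.
$$
Let $H:=\mathcal M(\mathbf 1_{B_2}|\nabla u|)\in L^2(\mathbb R^d)$. In $B_{1/2}$
we have $G\leq C\min\{H,\rho r^{-2}\}$. Given $\delta>0$, on the set
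$\{H\leq\delta r^{-2}\}$ we have $r^2G^2\leq C\delta H$. We pair this part of
$\tau$ with the $L^2$ bound in \eqref{Phi}, and the rest with the $L^\infty$ bound:
\begin{equation}
\label{J}
J(r)\leq c\rho^{3/2}\big(e_1+e_2\big)+c\delta\big(1+\|w\|_{L^4(B_{1/2})}\big),
\end{equation}
where
$$
e_1:=r^{-2}\|u-w\|^2_{L^2(D)},\qquad
e_2:=\int_{\{H>\delta r^{-2}\}}\min\{H,\rho r^{-2}\}^2 .
$$
Let $\tilde u\in W^{1,2}(\mathbb R^d)$ agree with $u$ on $B_1$. Since $\kappa$ is
radial, $|1-\hat\gamma_1(\xi)|\leq C\min\{1,|\xi|^2\}$. By Plancherel's theorem,
$$
e_1\leq C\int|\xi|^2|\hat{\tilde u}(\xi)|^2\min\{|r\xi|^2,|r\xi|^{-2}\}\,d\xi .
$$
It follows that
\begin{equation}
\label{e1}
e_1\to0\quad\text{as }r\downarrow0,\qquad\int_0^{1/100}e_1\,\frac{dr}r<\infty.
\end{equation}

\smallskip

\textit{Step 3 (case (i)).} Along some sequence $r\downarrow0$ we can keep $\rho$
constant. Then $\|w\|_{L^4(B_{1/2})}\leq cr^{-1/2}$, by interpolation between
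$L^2$ and $L^\infty$. Take $\delta=r$. Then $e_2\leq\int_{\{H>1/r\}}H^2\to0$. By
\eqref{J} and \eqref{e1}, $J(r)\to0$ along this sequence.

\smallskip

\textit{Step 4 (case (ii)).} Put $L:=\log\frac1r$ and $\rho:=c_0L^{2/3}$. Here
$c_0$ is so large that $1+\Rey(x,s)\leq\rho$ for all $x\in B_1$ and
$r\leq s\leq\frac12$. For such $s$,
$$
|u^r|\leq|u^r-u^s|+|u^s|\leq CsH+\rho/s\quad\text{in }B_1.
$$
The resulting bound is also true for $s<r$, since $|u^r|\leq\rho/r$. Minimizing
in $s$ gives $|u^r|^2\leq C\rho H+C\rho^2$. So $\|w\|_{L^4(B_{1/2})}\leq c\rho$. With
$\delta=1/L$, estimate \eqref{J} becomes
\begin{equation}
\label{J2}
J(r)\leq cL(e_1+e_2)+cL^{-1/3},\qquad
e_2\leq c\int_{\{H>e^{2L}/L\}}\min\{H,Le^{2L}\}^2 .
\end{equation}
We claim that
\begin{equation}
\label{sum}
\int_5^\infty(e_1+e_2)\,\frac{dL}{\log L}<\infty .
\end{equation}
For $e_1$ this follows from \eqref{e1}. For $e_2$, write $H(x)=e^{2h}$. By Fubini's
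theorem and $H\in L^2$, it suffices to bound
$$
\int_{\{L\geq5\,:\,L-\frac12\log L<h\}}\min\{1,L^2e^{4(L-h)}\}\,\frac{dL}{\log L}
$$
uniformly in $h$. Only large $h$ need to be considered, and then
$L\leq h+\log h$ on the domain of integration. The range $L\leq h-\log h$
contributes at most $h^2\cdot h^{-4}$. The remaining range has length at most
$2\log h$, and there $\log L\geq\frac12\log h$. This proves \eqref{sum}.

Since $\int^\infty\frac{dL}{L\log L}=\infty$, it follows from \eqref{sum} that
$\liminf_{L\to\infty}L(e_1+e_2)=0$. By \eqref{J2}, $\liminf_{r\downarrow0}J(r)=0$.
\end{proof}

\subsection{From the head pressure to the velocity}

That an upper bound on $\theta$ leads to regularity was discovered by
Frehse--R\r{u}\v{z}i\v{c}ka \cite{FR1} and Struwe \cite{St2}; see also
\cite{LY,GLWX}. We need a version that assumes no energy inequality and has an
explicit constant, so we include a proof. Its first ingredient is their
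weighted estimate.

\begin{lemma}
\label{FR}
Let $u$ be a weak solution in $B_1$. Assume that $\theta\leq M$ and
$\int_{B_1}(|u|^2+|p|)\leq M$. Then
$$
K_\infty(B_{1/4})^2+\int_{B_{1/4}}|\theta|\,|x|^{2-d}\,dx\leq CM.
$$
\end{lemma}

\begin{proof}
Let $y\in B_{1/4}$ and $0<s<\frac14$. Put $z:=x-y$,
$\varrho:=(|z|^2+s^2)^{1/2}$ and $\psi:=\varrho^{4-d}/(4-d)$. Then
$$
\nabla^2\psi=\varrho^{2-d}I-(d-2)\varrho^{-d}z\otimes z,\qquad
\Delta\psi=2\varrho^{2-d}+(d-2)s^2\varrho^{-d}\leq d|z|^{2-d}.
$$
Consequently,
$$
p\Delta\psi+\nabla^2\psi:u\otimes u
=\theta\Delta\psi-\tfrac{d-2}2s^2\varrho^{-d}|u|^2-(d-2)\varrho^{-d}(z\cdot u)^2 .
$$
We test $-\Delta p=\dv\dv(u\otimes u)$ with $\psi\eta$, where
$0\leq\eta\in C_c^\infty(B_{1/2}(y))$ equals $1$ on $B_{1/4}(y)$. The terms with
derivatives of $\eta$ are bounded by $CM$, uniformly in $s$. Hence
$$
\int\eta\Big((M-\theta)\Delta\psi+\tfrac{d-2}2s^2\varrho^{-d}|u|^2\Big)\leq CM .
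$$
Both terms are non-negative. The second one gives
$\Rey(y,s)^2\leq Cs^{2-d}\int_{B_s(y)}|u|^2\leq CM$. In the first one we put $y=0$,
let $s\downarrow0$, and use $|\theta|\leq(M-\theta)+M$.
\end{proof}

\begin{lemma}
\label{eps}
There is a generic $\varepsilon_0\in(0,1)$ such that every weak solution in $B_2$
with $K_\infty(B_1)\leq\varepsilon_0$ satisfies $|u|\leq C$ in $B_{1/4}$.
\end{lemma}

\begin{proof}
In any ball $B$ we can write $u=v+h$, where $v$ is the Stokes potential of
$-\dv(\mathbf 1_Bu\otimes u)$. Then
\begin{equation}
\label{split}
|v(x)|\leq C\int_B\frac{|u(y)|^2}{|x-y|^{d-1}}\,dy,\qquad
\sup_{\frac12B}|h|\leq C(|h|)_B.
\end{equation}
The second inequality holds because $h$ solves the homogeneous Stokes system in
$B$, and so is biharmonic.

Let $K:=K_\infty(B_1)$, $\sigma\leq\frac18$, $x\in B_\sigma$ and $r<\sigma$. Put
$R:=r/(2\sigma)$. Then $K_\infty(B_R(x))\leq K\leq1$, so Proposition
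\ref{cacc}(b) gives $(|u|^2)_B\leq CK^2R^{-2}$ on $B:=B_{R/2}(x)$. By
\eqref{split}, $(|v|)_B\leq CK^2/R$, and $|h|\leq CK/R$ on $\frac12B$. Thus
$$
\Rey(x,r)\leq C\sigma K+C\sigma^{1-d}K^2 .
$$
Choosing first $\sigma$ and then $\varepsilon_0$ small, we get
$K_\infty(B_\sigma)\leq\sigma^{3/4}K_\infty(B_1)$.

We iterate this, starting from the ball $B_{1/2}(y)$ with $y\in B_{1/2}$, and
obtain $K_\infty(B_s(y))\leq Cs^{3/4}$ for $s\leq\frac12$. By Proposition
\ref{cacc}(b), $\int_{B_s(y)}|u|^2\leq Cs^{d-1/2}$ for $s\leq\frac14$. Now use
\eqref{split} with $B=B_{1/2}$. Summation over dyadic annuli shows that
$|v|\leq C$ in $B_{1/2}$. Then $|h|\leq C$ in $B_{1/4}$.
\end{proof}

\begin{proposition}
\label{vel}
Under the assumptions of Lemma \ref{FR} with $M\geq1$, we have
$|u|\leq\exp(CM^{3d+1})$ in a neighbourhood of the origin.
\end{proposition}

\begin{proof}
By Lemma \ref{FR} and Fubini's theorem,
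$$
\int_0^{1/4}\Big(s^{2-d}\int_{B_s}|\theta|\Big)\frac{ds}s\leq CM.
$$
So, for any $\varepsilon\in(0,1)$, there is
$s\in[\frac14e^{-CM/\varepsilon},\frac14]$ with
$s^{2-d}\int_{B_s}|\theta|\leq\varepsilon$. We rescale $B_s$ to $B_1$ and keep the
notation. Now
$$
\|\theta\|_{L^1(B_1)}\leq\varepsilon,\qquad\theta\leq M,\qquad
K_\infty(B_1)\leq CM^{1/2}.
$$
Put $A:=M^{3/2}$. By Proposition \ref{cacc}(b),
$\|u\|_{W^{1,2}(B_{1/2})}+\|u\|_{L^4(B_{1/2})}\leq CA$. Together with
\eqref{press} and the $L^1$ bound on $\theta$, this gives
$\|\theta\|_{L^2(B_{1/2})}\leq CA^2$. By interpolation,
$\|\theta\|_{L^{4/3}(B_{1/2})}\leq C\varepsilon^{1/2}A$. Identity \eqref{head2} is
available in $B_{1/2}$, and it yields
$$
\int_{B_{1/4}}|\omega|^2\leq C\int_{B_{1/2}}|\theta|(1+|u|)\leq C\varepsilon^{1/2}A^2 .
$$
We have $\Delta u_j=\sum_i\partial_i(\partial_iu_j-\partial_ju_i)$. So the harmonic
field $h$ in $B_{1/4}$ with the same boundary values as $u$ satisfies
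$\|u-h\|^2_{L^2(B_{1/4})}\leq C\varepsilon^{1/2}A^2$. In particular, $|h|\leq CA$ in
$B_{1/8}$. Since $|p|\leq|\theta|+\frac12|u|^2$, we get for $t\leq\frac18$
$$
t^2M+t^{2-d}\int_{B_t}(|u|^2+|p|)\leq CA^2\big(t^2+t^{2-d}\varepsilon^{1/2}\big).
$$
Take $\varepsilon=t^{2d}$. Lemma \ref{FR}, rescaled to $B_t$, gives
$K_\infty(B_{t/4})\leq CAt$. This is at most $\varepsilon_0$ if $t$ is a small
generic multiple of $1/A$. Then Lemma \ref{eps} gives $|u|\leq C/t$ near the
origin. In the original variables,
$$
|u|\leq\frac C{st}\leq CA\exp(CMA^{2d})\leq\exp(CM^{3d+1}).\qedhere
$$
\end{proof}

We can now finish the proof of Theorem \ref{thm1}. By Proposition \ref{headb}
and \eqref{basic}, after rescaling $B_{1/4}$ to $B_1$ the assumptions of
Proposition \ref{vel} hold with $M=CE^N$. Therefore
\begin{equation}
\label{final}
|u|\leq\exp(CE^N)\quad\text{in a neighbourhood of the origin.}
\end{equation}
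\hfill\qed

\section{Proof of Theorem \ref{thm2}}

We may assume that $x_0=0$ and $R=1$. Put $K:=K_q(B_1)$. Since $q\geq6$,
Proposition \ref{cacc}(a) gives $\|u\|_{W^{1,2}(B_{1/2})}\leq C(1+K)^3$. Also,
$K_q(B_{1/4})\leq CK$. Thus the solution $\frac14u(\cdot/4)$ has $E\leq C(1+K)^3$.
Being smooth, it satisfies (\textit{i}). So \eqref{final} applies to it and gives
the required bound.\hfill\qed

\section{Proof of Theorem \ref{thm3}}

If $\Rey$ is bounded, then $u$ is smooth by Theorem \ref{thm1}, and $K_q(B_R)$ is
bounded. So it suffices to prove the second assertion. Fix $x_0\in\mathbb R^d$. For
$R>2|x_0|$ we have $K_q(B_{R/2}(x_0))\leq CK_q(B_R)$. By Theorem \ref{thm2}, along
a sequence $R\to\infty$,
$$
|u(x_0)|\leq2R^{-1}\exp\big(C+o(\log R)\big)\to0 .
$$
\hfill\qed

\section{Further discussion}

1. We do not prove that all weak solutions in dimension five are smooth. Finite
Dirichlet integral gives only $\Rey(x,r)=o(r^{2-d/2})$, which for $d=5$ misses
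Theorem \ref{thm1} by the power $r^{-1/2}$.

\smallskip

2. The exponent $\frac23$ in (\textit{ii}) is the reciprocal of the exponent in
\eqref{Phi}. The latter comes from the single term $w\otimes\nabla\phi$; all other
terms of $r^2\Phi$ are $O(\rho)$. We do not claim that $\frac23$ is optimal.

\smallskip

3. The additional hypothesis in (\textit{i}) for $d\geq7$ is used only for the
terms supported where $\nabla\eta\neq0$ in the proof of Proposition \ref{headb}.
It holds, for instance, if $u=\dv F$ with $F\in L^q_{\loc}$, because $\Rey^*$ is
then dominated by the maximal function of $F$.

\smallskip

4. Theorem \ref{thm3} concerns weak solutions in the whole space. The Landau
solutions \cite{Sv}, regarded as functions on $\mathbb R^d$ that depend on three
variables, have bounded $\Rey$. They solve \eqref{ns} only outside a subspace of
codimension three, and they are not in $W^{1,2}_{\loc}$.

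\smallskip

5. All our results are interior. On a wall with the no-slip condition,
$\theta$ equals the unknown pressure, and the argument of Proposition
\ref{headb} does not bound it there.

\end{document}
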